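\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\renewcommand\labelenumi{{\rm(\textit{\roman{enumi}})}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cores}{cores}
\newcommand\shom{\mathscr H\!\mathit{om}}
\newcommand\sext{\mathscr E\!\mathit{xt}}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\G{\mathbb G}
\newcommand\QZ{\Q_p/\Z_p}
\newcommand\HH{\mathrm H}
\newcommand\DD{\mathrm D}
\newcommand\bA{\mathbf A}
\newcommand\bH{\mathbf H}
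\newcommand\bX{\mathbf X}
\newcommand\bU{\mathbf U}
\newcommand\bS{\mathbf S}
\newcommand\bZ{\mathbf Z}
\newcommand\longto{\longrightarrow}

\title{The Pairings of Grothendieck, Bester and Shafarevich\\ over Imperfect Residue Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field whose residue field $k$ is separably closed of characteristic $p$, with $[k:k^p]=p^r$. For $r>0$, Grothendieck's duality conjecture for N\'eron models is known to be false. We prove that local duality for abelian varieties holds for every $r$, once the dual variety is given a Tate twist by $r$. This extends the duality theorems of Shafarevich and Bester to imperfect residue fields and gives a corrected form of Grothendieck's conjecture. There is no hypothesis on the reduction, on $p$, or on the characteristic of $K$.
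\end{abstract}

\section{Introduction}

Throughout, $K$ is a complete discretely valued field with valuation ring $R$, and the residue field $k$ is separably closed of characteristic $p>0$. Fix dual abelian varieties $A_K$ and $A'_K$. Write $A$, $A'$ for their N\'eron models and $\phi$, $\phi'$ for the groups of components.

If $k$ is perfect, $A(R)$ is the group of points of a proalgebraic group $\bA$ over $k$, and local duality consists of three theorems. \emph{Shafarevich's pairing} identifies $\HH^1(K,A'_K)$ with $\Ext^1(\bA,\Q/\Z)$, \cite{Sh,Beg,Bes,Be}. \emph{Bester's pairing} is the corresponding duality for finite flat group schemes over $R$, \cite{Bes,Beg}. \emph{Grothendieck's pairing} $\phi\times\phi'\to\Q/\Z$ is perfect. This last statement was conjectured in \cite{SGA7}, IX, 1.3, and proved by B\'egueri \cite{Beg} in mixed characteristic, by Werner \cite{We} for semistable reduction, and by Suzuki \cite{Su1} in general. Loerke \cite{Lo} showed that for semistable reduction the $p$-part of Grothendieck's pairing is induced by Bester's.

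Imperfect residue fields occur along divisors on bases of dimension at least two. There Grothendieck's pairing can degenerate, as Bertapelle and Bosch discovered \cite{BB}. Some parts of a replacement are known. Kato \cite{K3} proved a duality for unipotent groups over $k$ when $[k:k^p]=p^r$ is finite. In it, $\QZ$ is replaced by
\[
\nu=\varinjlim_n W_n\Omega^r_{\log}.
\]
In mixed characteristic, Kato and Suzuki \cite{KS} obtained a duality over $K$ for the coefficients $\Z/p^n(j)$. Bertapelle and Suzuki \cite{BS} constructed $\bA$ for such $k$. In mixed characteristic they embedded its $p$-adic completion into the first cohomology of the Tate module, and they left the higher degrees open. For higher local fields, see Galet \cite{Ga} on finite coefficients, and Izquierdo \cite{Iz}, who pairs $A_K$ with a twist of $A'_K$ modulo divisible subgroups.

In this article we prove all three theorems for every finite $r$, every abelian variety, and both characteristics of $K$. Shafarevich's duality takes the form of an exact sequence (theorem \ref{shaf})
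\begin{equation}\label{main}
\bigoplus_{L/K}A'_K(L)\otimes(R_L^\times)^{\otimes r}\otimes\QZ
\to\HH^{r+1}(K,A'_K[p^\infty](r))\to\Ext^1(\bA,\nu)\to0 .
\end{equation}
Here $L$ runs through the finite separable extensions of $K$, with valuation rings $R_L$. The first map is the Galois symbol of Somekawa \cite{So}, and the second is a cup product. For $r=0$ the cokernel of the first map is the $p$-part of $\HH^1(K,A'_K)$. Bester's duality becomes a similar sequence (theorem \ref{bester}).

The correction of Grothendieck's conjecture is theorem \ref{groth}. The symbols in \eqref{main} define a group $\bS_n$ over $k$, which is $\bA'/p^n$ for $r=0$. We construct a surjection
\[
\gamma\colon\bS_n\longto\shom(A_k,\nu)/p^n
\]
whose kernel has no wound quotient. Wound unipotent groups play the role that finite groups play over a perfect field. For purely additive reduction and large $n$, the map $\gamma$ is a perfect pairing between the largest wound quotients of $\bS_n$ and of the $p$-part of $A_k$. On symbols defined over $K$ it is Grothendieck's pairing multiplied by a logarithmic $r$-form. So the classical pairing is a restriction of $\gamma$. It omits the norms of symbols from extensions of $K$, and this accounts for the example of \cite{BB}.

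We follow Kato and Suzuki in regarding the cohomology of $K$ as a sheaf on $k$, and we use Shafarevich's duality for semistable reduction and perfect $k$ as an input. Section 2 sets up the sheaves and proves the duality for finite group schemes over $K$. Section 3 contains the geometric step. A non-trivial torsor under a semistable abelian variety stays non-trivial over one of $r+1$ explicit extensions with perfect residue field, and a reciprocity law then produces a symbol that detects it. In section 4 we turn this detection into a generation statement and descend to arbitrary reduction.

\section{Relatively Perfect Groups}

\subsection{Kato's Duality}

All group schemes are commutative. Let $F$ be a field of characteristic $p$ with $[F:F^p]=p^s<\infty$. We need the case $F=k$, $s=r$, and in equal characteristic also $F=K$, $s=r+1$.

An $F$-algebra is \emph{relatively perfect} if its relative Frobenius is bijective. Such algebras are geometrically reduced. We consider \'etale sheaves on them. A smooth group $G$ of finite type defines a sheaf, again denoted by $G$. It is represented by $\varprojlim\mathfrak R^mG$, where $\mathfrak R$ is Weil restriction along the Frobenius of $F$ (\cite{BS}, \S2). All $\mathfrak R^mG$ define the same sheaf, and every morphism of sheaves $G\to H$ comes from an algebraic morphism $\mathfrak R^mG\to H$.

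A sheaf is \emph{unipotent} if it comes from a smooth group of finite type killed by a power of $p$; it need not be connected. It is \emph{split} if it is a successive extension of copies of $\G_a$, and \emph{wound} if it is unipotent and receives no non-zero morphism from $\G_a$. Let $\mathcal D_u(F)$ be the category of bounded complexes with unipotent cohomology. Put
\[
\nu_n(j)=W_n\Omega^j_{\log},\qquad \nu_F=\varinjlim\nu_n(s),\qquad \DD_F=\mathrm R\shom(-,\nu_F).
\]
For $F=k$ we write $\nu$ and $\DD$. A complex $M$ is \emph{reflexive} if $M\to\DD_F\DD_FM$ is an isomorphism. We use the following results of \cite{K3}, \S\S3--4, \cite{BS}, \S8, and \cite{Su2}.

\begin{thm}\label{kato}\leavevmode
\begin{enumerate}
\item Unipotent sheaves are closed under kernels, cokernels and extensions.
\item Multiplication and the sequence $0\to\nu_1(s)\to\Omega^s\xrightarrow{1-C}\Omega^s\to0$ induce $\DD_F\G_a=\Omega^s[-1]$. The wedge product induces $\DD_F\nu_1(j)=\nu_1(s-j)$.
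\item A unipotent sheaf is an extension of a wound one by a split one. The functor $\shom(-,\nu_F)$ is an involution on wound sheaves.\qed
\end{enumerate}
\end{thm}

A unipotent group embeds into a product of Witt groups, and the quotient is split. Hence $\G_a$ generates $\mathcal D_u(F)$. This category is therefore stable under $\DD_F$, and its objects are reflexive. If $V$ is split, so is $\DD_FV[1]$.

Let $(G_j)$ be an inverse system of quasi-compact, separated, relatively perfect group schemes with affine transition maps, and let $(H_i)$ be a direct system of unipotent sheaves. The Breen--Deligne resolution expresses $\Ext$ through the \'etale cohomology of powers of the first argument. Hence
\begin{equation}\label{limit}
\Ext^q(\varprojlim G_j,\varinjlim H_i)=\varinjlim_{i,j}\Ext^q(G_j,H_i),
\end{equation}
and likewise for $\sext^q$.

For a finite group scheme $N$ of $p$-power order, let $\underline N$ be its derived direct image from the flat site. If $N$ is the kernel of an isogeny $G\to H$ of smooth groups, then $\underline N=[G\to H]$. Such two-term complexes are always placed in degrees $0$ and $1$.

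\begin{lemma}\label{finite}
The complex $\underline N$ lies in $\mathcal D_u(F)$. So does $[G\to H]$ for any morphism of smooth groups of finite type whose kernel and cokernel are killed by a power of $p$.
\end{lemma}

\begin{proof}
The group $N$ has a filtration whose steps are \'etale, or $\alpha_p$, or $M\otimes\mu_p$ with $M$ \'etale and killed by $p$. The first two cases are clear. In the third, $\underline N[1]=M\otimes\nu_1(1)$ is the kernel of $1-C\colon M\otimes\Omega^1_{\rm closed}\to M\otimes\Omega^1$, a morphism of vector groups.

Let $J$ be the kernel of $G\to H$, and choose an infinitesimal subgroup $J'$ with $J/J'$ smooth. Each arrow in $G\to G/J'\to G/J\to H$ has its cone in $\mathcal D_u(F)$.
\end{proof}

\subsection{Ind-Unipotent Groups}

From now on, the site of $k$ consists of those relatively perfect algebras which are filtered colimits of smooth $k$-algebras. It contains all relatively perfect fields and affine coverings of all group schemes used below. By the Breen--Deligne resolution, the restriction does not affect the statements above. A \emph{geometric point} is a separably closed, relatively perfect field over $k$. Evaluation at a geometric point is exact and commutes with colimits.

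\begin{defn}
A sheaf is \emph{ind-unipotent} if it is the colimit of a sequence of unipotent sheaves. It is \emph{pro-split} if it is the limit of a sequence of split sheaves, and \emph{strictly pro-split} if moreover the transition maps are surjective with split kernels.
\end{defn}

A pro-split group $T=\varprojlim T_j$ is an integral affine scheme. By \eqref{limit},
\[
T^\vee:=\DD T[1]=\varinjlim\DD T_j[1]
\]
is an ind-unipotent sheaf. If $T$ is strictly pro-split, the transition maps of this colimit are injective. Also by \eqref{limit}, a morphism from $T$ to an ind-unipotent sheaf factors through some $T_j$.

\begin{lemma}\label{ind}\leavevmode
\begin{enumerate}
\item Ind-unipotent sheaves are closed under kernels, cokernels and extensions.
\item Let $G$ be ind-unipotent. If $S$ is contained in a geometric point $k'$, then $G(S)\to G(k')$ is injective. If $G$ vanishes at all geometric points, then $G=0$.
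\item Every ind-unipotent sheaf embeds into $T^\vee$ for some pro-split $T$.
\item Strictly pro-split groups are reflexive.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) follows from theorem \ref{kato}, since morphisms and extensions come from finite levels by \eqref{limit}. Write $G=\varinjlim G_j$. The first part of (ii) holds because each $G_j$ is separated. For the second, apply the first to the components of the $G_j$, which are integral.

For (iii), embed $G_1$ into a split group $V_1$. Given $G_j\subseteq V_j$, the push-out of $V_j$ along $G_j\to G_{j+1}$ is unipotent and contains $G_{j+1}$. Embed it into a split group $V_{j+1}$. Then $G\subseteq\varinjlim V_j=T^\vee$ for $T=\varprojlim\DD V_j[1]$.

In (iv) we have $\DD\DD T=\mathrm R\varprojlim T_j$. This is $T$, because on affine schemes the $T_j$ are acyclic and the transition maps are surjective on sections.
\end{proof}

\subsection{Duality for Finite Group Schemes}

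Fix a uniformiser $\pi$. A relatively perfect $k$-algebra $S$ has a unique $\pi$-adically complete, flat lifting $h(S)$ to $R$, and $h(S)/\pi^m$ is formally \'etale over $R/\pi^m$ (\cite{K2}, \S1). Put $K_S=h(S)[1/\pi]$.

If $K$ has characteristic $0$, we use \'etale sheaves on all $K$-algebras, and $\Z/p^n(j)=\mu_{p^n}^{\otimes j}$. If $K=k((\pi))$, then $K_S=S((\pi))$ is relatively perfect over $K$. In this case we use \'etale sheaves on all relatively perfect $K$-algebras, and $\Z/p^n(j)=\nu_n(j)[-j]$.

For a complex $M$ over $K$, let $\Psi M$ be the sheafification of $S\mapsto\mathrm R\Gamma(K_S,M)$, with cohomology sheaves $\Psi^iM$. The functor $\Psi$ inherits the derived cup product (cf.\ \cite{Lo}, \S2). There is a trace morphism
\[
\tr\colon\Psi(\QZ(r+1))[r+1]\longto\nu .
\]
In characteristic $0$ it is constructed in \cite{KS}. In characteristic $p$ it is induced by the residue $W_n\Omega^{r+1}_{S((\pi))}\to W_n\Omega^r_S$ (\cite{K1}, \S2; \cite{Ru}, \S2). On geometric points it is the tame symbol. For any relatively perfect field $k'$ it induces Kato's residue isomorphism (\cite{K2}; \cite{K4}, \S1)
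\[
\partial\colon\HH^{r+2}(K_{k'},\Z/p^n(r+1))\xrightarrow{\ \sim\ }\HH^1(k',\nu_n(r))\subseteq\HH^1(k',\nu).
\]

\begin{lemma}\label{cores}
Let $L/K$ be finite and separable, with residue field $l$.
\begin{enumerate}
\item The functor $k'\mapsto l\otimes_kk'$ is an equivalence between relatively perfect fields over $k$ and over $l$, and $L_{l\otimes k'}=L\otimes_KK_{k'}$.
\item Corestriction from $L_{l\otimes k'}$ to $K_{k'}$ is bijective on $\HH^{r+2}(-,\Z/p^n(r+1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $q=p^m$ with $l^q\subseteq k$. An inverse in (i) is $l'\mapsto k\otimes_{l^q}l'^q$, and the second assertion is the uniqueness of liftings.

The tame symbol commutes with norms. So for (ii) it suffices that the norm from $l\otimes k'$ to $k'$ is bijective on the Milnor group $K_r/p^n$, for all $k'$. Identify $k'^{1/q}$ with $k'$ by Frobenius. Restriction on $K_r$ then becomes multiplication by $q^r$, which is the degree. Since $K_r$ has no $p$-torsion (Izhboldin), the norm becomes the identity. Now apply this to the two overlapping steps of the tower $k'^{1/q}\supseteq l\otimes k'\supseteq k'\supseteq(l\otimes k')^q$.
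\end{proof}

Let $N$ be a finite $K$-group scheme of $p$-power order, with Cartier dual $N^D$. In characteristic $0$ put $\underline N=N$. Define
\[
N^D(r)=\mathrm R\shom(\underline N,\QZ(r+1)).
\]
In characteristic $0$ this is the usual Tate twist of $N^D$. In characteristic $p$ it is $\DD_K\underline N[-r-1]$, which for $r=0$ is $\underline{N^D}$ by the duality of Artin and Milne \cite{AM}. Taking $N=A_K[p^n]$ defines $A'_K[p^n](r)$, and the middle term of \eqref{main} is the colimit over $n$.

\begin{prop}\label{findual}
Cup product and trace make $\Psi\underline N$ and $\Psi(N^D(r))[r+1]$ each other's duals under $\DD$. In characteristic $0$, both lie in $\mathcal D_u(k)$.
\end{prop}

\begin{proof}
Suppose that $K$ has characteristic $0$. For $N=\Z/p$ the assertion is \cite{KS}, theorem 3.4. It is proved there on relative perfections of smooth algebras. It extends to our site because $\HH^i(K_S,N)$ commutes with filtered colimits in $S$, by invariance under henselisation and completion (\cite{BC}, \S2.3).

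The assertion is stable under extensions and direct summands. Choose $L/K$ of degree prime to $p$ over which $N$ is a successive extension of copies of $\Z/p$. Then $N$ is a direct summand of $\Res_{L/K}N_L$. The residue field of $L$ is $k$, we have $\Psi_K\circ\Res_{L/K}=\Psi_L$, and $\tr_K\circ\cores=\tr_L$ as one sees on geometric points. This settles characteristic $0$.

In characteristic $p$ we show that $\Psi M$ and $\Psi\DD_KM$ are each other's duals for all $M\in\mathcal D_u(K)$. This suffices by lemma \ref{finite}, and we may assume $M=\G_a$. The pairing is then
\[
S((\pi))\times\Omega^{r+1}_{S((\pi))}\xrightarrow{\ \rm res\ }\Omega^r_S\longto\nu[1].
\]
It pairs the coefficient of $\pi^i$ with that of $\pi^{-i}\dlog\pi$, as in theorem \ref{kato} (ii). Each side is the direct sum of a countable product and a countable sum of copies of $\G_a$. The functor $\DD$ turns these sums into products, and by \eqref{limit} it turns these products into sums.
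\end{proof}

\subsection{Congruence Subgroups}

Let $G$ be a smooth $K$-group of finite type and of dimension $d$. Choose a smooth affine $R$-scheme $Y$ with a section, whose generic fibre is a neighbourhood of the origin in $G$. Let $\Lambda_m(S)$ be the set of points of $Y(h(S))$ that agree with the section modulo $\pi^m$. In \'etale coordinates this set is $(\pi^mh(S))^d$. For large $m$, the $\Lambda_m$ are subgroups of $\Psi^0G$ with $\Lambda_m/\Lambda_{m+1}\cong\G_a^d$, so they are strictly pro-split. We call them \emph{congruence subgroups} of $G$.

In characteristic $p$ we regard $G$ as a sheaf, and we admit the congruence subgroups of any smooth group that defines this sheaf.

\begin{lemma}\label{cong}\leavevmode
\begin{enumerate}
\item A morphism $G\to H$ maps all sufficiently small congruence subgroups of $G$ into a given one of $H$. If $\Lambda\subseteq\Lambda'$ are congruence subgroups of $G$, then $\Lambda'/\Lambda$ is unipotent.
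\item If $G\to G''$ is a surjection of sheaves, its kernel $G'$ comes from a smooth group. There are arbitrarily small congruence subgroups forming an exact sequence $0\to\Lambda'\to\Lambda\to\Lambda''\to0$.
\item If $G$ is killed by a power of $p$, the cone of $\Lambda\to\Psi G$ has ind-unipotent cohomology. In characteristic $p$ we have moreover $\Psi^iG=0$ for $i\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An algebraic morphism is given near the origin by convergent power series, so the first claim holds for it. It remains to compare $G$ with $\mathfrak RG$. For the latter, use the Weil restriction of $Y$ along the Frobenius of $R$. Its $m$-th congruence subgroup is $\Lambda_{pm}$. For the second claim choose $\Lambda_{m'}\subseteq\Lambda'_m\subseteq\Lambda$. Then $\Lambda'/\Lambda$ is the cokernel of $\Lambda/\Lambda_{m'}\to\Lambda'/\Lambda'_m$.

(ii) We may assume that the morphism is algebraic. Let $G'$ be the largest smooth subgroup of its kernel. It has the same points as the kernel in geometrically reduced algebras. Hence $G/G'$ defines the sheaf $G''$. The morphism $G\to G/G'$ is smooth, so it is a projection in suitable \'etale coordinates.

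(iii) In characteristic $0$ the group $G$ is finite, and we apply proposition \ref{findual}. In characteristic $p$ the assertions are clear for $\G_a$. By (i) they do not depend on $\Lambda$. By (ii) they pass to split groups, and then to kernels of surjections between split groups.
\end{proof}

\section{Torsors in the Case of Semistable Reduction}

\subsection{Residual Perfections}

Choose $t_1,\dots,t_r\in R$ lifting a $p$-basis of $k$. For $0\le j\le r$ let $R_j$ be the $\pi$-adic completion of
\[
R[T_1^{1/p^\infty},\dots,T_r^{1/p^\infty}]/(T_i-t_i-\delta_{ij}\pi)_{1\le i\le r}.
\]
This is a discrete valuation ring with uniformiser $\pi$ and algebraically closed residue field $\bar k$. Let $K_j$ be its field of fractions. The idea of varying such perfections is due to Borger \cite{Bo}. A single one does not detect smoothness, but these $r+1$ together do.

\begin{prop}\label{smooth}
Let $Y$ be a flat $R$-scheme of finite type which is regular at $y\in Y(\bar k)$. If $y$ lifts to $Y(R_j)$ for all $j$, then $Y$ is smooth over $R$ at $y$.
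\end{prop}

\begin{proof}
Let $O$ be the local ring at $y$, and let $y_j\colon O\to R_j$ be the lifts. Since $\pi$ is a uniformiser of $R_0$, it does not lie in the square of the maximal ideal of $O$. Thus $O/\pi$ is regular.

Let $\iota\colon R\to R_0/\pi^2$ be the structure map, and let $\partial_j$ be the derivation $\partial/\partial t_j$ of $k$. For $j\ge1$, the map $c\mapsto\iota(c)-\pi\partial_j(\bar c)$ is a ring homomorphism. It sends $t_i+\delta_{ij}\pi$ to $\iota(t_i)$ for every $i$. It therefore extends to a homomorphism $\rho_j\colon R_j\to R_0/\pi^2$ which preserves the roots of the $T_i$ and is the identity on $\bar k$.

The two homomorphisms $y_0$ and $\rho_jy_j$ from $O$ to $R_0/\pi^2$ agree modulo $\pi$. Their difference is $\pi$ times a derivation $O/\pi\to\bar k$ extending $\partial_j$. Hence $\Omega^1_k\otimes\bar k\to\Omega^1_{O/\pi}\otimes\bar k$ is injective. A regular local $k$-algebra with this property is geometrically regular (\cite{St}, tag 07E5).
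\end{proof}

\subsection{Rigid Uniformisation}

\begin{prop}\label{inject}
If $A_K$ has semistable reduction, then the restriction map $\HH^1(K,A_K)\to\prod_{j=0}^r\HH^1(K_j,A_K)$ is injective.
\end{prop}

\begin{proof}
We first prove injectivity for the coefficients $\Q/\Z$. If a cyclic extension $L/K$ embeds into all $K_j$, then $R_L$ is \'etale over $R$ by proposition \ref{smooth}. Hence $L=K$.

Next let $B$ be an abelian scheme over $R$, and let $Y_K$ be a $B_K$-torsor with a point in every $K_j$. We use Raynaud's homogeneous model (cf.\ \cite{LLR}, \S8). If $m$ kills the class of $Y_K$, there is a finite morphism $\rho\colon Y_K\to B_K$ with $\rho(b+y)=mb+\rho(y)$. Let $Y$ be the normalisation of $B$ in $Y_K$. It is finite over $B$, because $R$ is excellent. The action extends to $Y$, because $B\times_RY$ is normal.

By properness there are points $y_j\in Y(R_j)$. The orbit map $B_{R_0}\to Y_{R_0}$ of $y_0$ is proper and has dense image, so it is surjective. Thus $B(\bar k)$ acts transitively on $Y(\bar k)$. Since $Y$ is normal and excellent, it is regular at some $y\in Y(\bar k)$. The maps $B(R_j)\to B(\bar k)$ are surjective, so we can translate each $y_j$ to a lift of $y$. By proposition \ref{smooth}, $Y$ has a smooth point. Hence $Y(R)\ne\emptyset$.

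In general, rigid uniformisation \cite{BL} gives exact sequences of Galois modules
\[
0\to\Z^d\to E\to A_K\to0,\qquad 0\to\G_m^d\to E\to B_K\to0,
\]
with $B$ an abelian scheme. They are compatible with extension to $K_j$. Over $K$ and over each $K_j$, the group $\HH^1(E)$ injects into $\HH^1(B_K)$, and the sequence
\[
0\longto\HH^1(E)\longto\HH^1(A_K)\longto\HH^1(\Q/\Z)^d
\]
is exact. Suppose that $\alpha\in\HH^1(K,A_K)$ dies in all $K_j$. By the first step it comes from $\HH^1(K,E)$. Its image in $\HH^1(K,B_K)$ also dies in all $K_j$, so it vanishes by the second step.
\end{proof}

\subsection{Tate's Pairing}

Let $\alpha\in\HH^1(K,A_K)[p^n]$, and let $k'$ be a relatively perfect field. For $a'\in A'_K(K_{k'})$, Tate's pairing gives a class $(\alpha,a')\in\Br(K_{k'})[p^n]$. Up to sign it is $x\cup\delta a'$, where $x\in\HH^1(K,A_K[p^n])$ lifts $\alpha$ and $\delta$ is the Kummer map. For $u\in(h(k')^\times)^r$ put
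\[
(\alpha,a',u)=(\alpha,a')\cup\{u_1,\dots,u_r\}\in\HH^{r+2}(K_{k'},\Z/p^n(r+1)).
\]

\begin{thm}\label{detect}
Suppose that $A_K$ has semistable reduction. For every non-zero $\alpha\in\HH^1(K,A_K)[p^n]$ there are $k'$, $a'$ and $u$ with $(\alpha,a',u)\ne0$. For all but finitely many $\alpha$, one can take $a'$ in the kernel of reduction.
\end{thm}

\begin{proof}
Over $K_j$, Shafarevich's duality says that cup product and valuation identify $\HH^1(K_j,A_K)$ with $\Ext^1(\bA'_j,\Q/\Z)$ (\cite{Su1}, theorems A and B). Here $\bA'_j$ is the connected proalgebraic group with points $A'^0(R_j)$; semistability is used to identify it. By construction, the cover attached to $\alpha$ has fibre $\pm\partial(\alpha,a_0)\in\HH^1(\kappa,\Q/\Z)$ at a point $a_0\in\bA'_j(\kappa)$, for any perfect field $\kappa\supseteq\bar k$.

If $\alpha\ne0$, this cover is non-trivial for some $j$, by proposition \ref{inject}. The covers which are trivial on the kernel of reduction form the group $\Ext^1(A'^0_{\bar k},\Q/\Z)$. Its $p^n$-torsion is finite, since $A'^0_{\bar k}$ is semiabelian. So for all but finitely many $\alpha$, the cover is non-trivial on the kernel of reduction for some $j$. Fix such a $j$. Let $a_0$ be the generic point of $\bA'_j$, or of the kernel of reduction, and let $\kappa$ be its residue field. Then
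\[
\partial(\alpha,a_0)\ne0,\qquad a_0\in A'^0(O_0),
\]
where $O_0$ is the complete lifting of $\kappa$ over $R_j$.

We now thicken $\kappa$ to a relatively perfect algebra. Since $k$ is formally \'etale over $\mathbb F_p[t_1,\dots,t_r]$, the inclusion $k\subseteq\kappa$ lifts to
\[
k\longto S=\kappa[[x_1,\dots,x_r]],\qquad t_i\longmapsto t_i+x_i .
\]
The $t_i+x_i$ form a $p$-basis of $S$, so $S$ is relatively perfect over $k$. Put $O=h(S)$ and lift $x_i$ to $u_i\in O$. Then $O$ is a complete regular local ring with parameters $\pi,u_1,\dots,u_r$. By formal \'etaleness, $S\to\kappa$ lifts to an $R$-morphism $O\to O_0$. It identifies $O_0$ with $O/(u_1,\dots,u_r)$.

By smoothness, $a_0$ lifts to $a'\in A'^0(O)$. If $a_0$ is trivial modulo $\pi$, we choose $a'$ trivial modulo $\pi$. We obtain $\beta=(\alpha,a')\in\Br(O[1/\pi])[p^n]$. For $0\le i\le r$ put $O_i=O/(u_{i+1},\dots,u_r)$ and
\[
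c_i=\beta|_{O_i}\cup\{u_1,\dots,u_i\}\in\HH^{i+2}(\operatorname{Frac}O_i,\Z/p^n(i+1)).
\]

The scheme $\Spec O_i$ is excellent and its closed point is perfect. By \cite{K4}, proposition 1.7, the residue maps between the groups $\HH^{e+1}(\kappa(z),\Z/p^n(e))$, for points $z$ of dimension $e$, form a complex. The class $c_i$ has residues only along $\pi,u_1,\dots,u_i$, and its residue along $u_i$ is $\pm c_{i-1}$. At the prime $(\pi,u_i)$ we therefore get
\[
\partial_{x_i}\partial_\pi c_i=\pm\,\partial_\pi c_{i-1}.
\]
Since $\partial_\pi c_0\ne0$, induction gives $\partial_\pi c_r\ne0$. Let $k'=\operatorname{Frac}S$. Then $h(k')$ is the completion of $O_{(\pi)}$, the $u_i$ are units in it, and $\partial(\alpha,a',u)=\partial_\pi c_r\ne0$.
\end{proof}

\section{Duality for Arbitrary Reduction}

\subsection{The Kummer Complex}

Following \cite{BS}, put $\bA(S)=A(h(S))$. This is the limit of the groups $\bA_m(S)=A(h(S)/\pi^m)$. We have $\bA_1=A_k$, and $\bA_{m+1}$ is an extension of $\bA_m$ by a vector group. For a relatively perfect field $k'$, N\'eron models commute with the base change $R\to h(k')$ (\cite{BLR}, 7.2). Hence $\bA(k')=A_K(K_{k'})$.

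Let $f\colon A_K\to\tilde A_K$ be an isogeny of $p$-power degree, with kernel $N$. Consider the distinguished triangle
\[
P\longto C\longto Q\longto P[1],\qquad P=[\bA\to\tilde\bA],\quad C=\Psi\underline N .
\]
Dualising its first arrow and using proposition \ref{findual}, we obtain
\[
\theta\colon\ \bH:=\Psi^{r+1}(N^D(r))=\HH^0\DD C\ \longto\ \bX:=\HH^0\DD P .
\]

\begin{lemma}\label{kummer}\leavevmode
\begin{enumerate}
\item $P$ is reflexive, and $\DD P$ has ind-unipotent cohomology.
\item $Q$ has ind-unipotent cohomology, which vanishes in degrees $\le0$. For a geometric point $k'$, the group $(\HH^1Q)(k')$ is the image of $\HH^1(K_{k'},N)$ in $\HH^1(K_{k'},A_K)$.
\item $\DD P$ and $\DD C$ have no cohomology in positive degrees.
\item For every pro-split $T$ there is an exact sequence
\[
0\longto\Hom(\bX,T^\vee)\xrightarrow{\ \theta^*\ }\Hom(\bH,T^\vee)\longto\Hom(T,\HH^1Q).
\]
\end{enumerate}
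\end{lemma}

\begin{proof}
(i) By lemma \ref{finite}, the complexes $P_m=[\bA_m\to\tilde\bA_m]$ lie in $\mathcal D_u(k)$. By \eqref{limit}, $\DD P=\varinjlim\DD P_m$. The kernel of $P\to P_1$ consists of two strictly pro-split groups, which are reflexive.

(ii) For large $m$, the kernel of $P\to P_m$ consists of congruence subgroups. By lemma \ref{cong} (i), we may replace $P$ by any complex $[\Lambda\to\tilde\Lambda]$ of congruence subgroups when proving the first assertion. Let $E=\HH^0\underline N$, a finite \'etale group, and let $U=\HH^1\underline N$. Apply lemma \ref{cong} (ii) to the exact sequences of sheaves
\[
0\to E\to A_K\to A_K/E\to0,\qquad 0\to A_K/E\to\tilde A_K\to U\to0 .
\]
Up to objects of $\mathcal D_u(k)$, this exhibits $Q$ as an extension of $\Psi E$ and a shift of the cone of $\Lambda_U\to\Psi U$. Lemma \ref{cong} (iii) gives the first assertion. At a geometric point, the Kummer sequence shows that $P\to C$ is bijective on $\HH^0$ and injective on $\HH^1$, with the stated cokernel. Now use lemma \ref{ind} (ii).

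(iii) Let $M$ be $P$ or $C$. The complex $\DD M$ is bounded, and its cohomology in positive degrees is ind-unipotent. For $C$ in characteristic $p$, this follows from lemma \ref{cong} (iii): the complex $\DD_K\underline N$ lives in degrees $-1$ and $0$, since $\sext^1(E,\nu_K)=0$. Moreover $\HH^0M=\Psi^0E$ is the finite constant group $N(K)$. Indeed, this can be checked on geometric points, and $K$ is separably closed in $K_{k'}$ by lemma \ref{cores}.

Suppose that the top cohomology sheaf of $\DD M$ has degree $i>0$, and embed it into some $T^\vee$. This gives a non-zero morphism $\DD M\to\DD(T[i-1])$. As $M$ is reflexive, it corresponds to a non-zero morphism $T[i-1]\to M$. For $i>1$ there is none. For $i=1$ there is none either, because $T$ is connected.

(iv) By (iii) and reflexivity, $\Hom(\HH^0\DD M,T^\vee)=\Hom(T,M[1])$ for $M=P,C$. By (ii), $\Hom(T,Q)=0$ and $\Hom(T,Q[1])=\Hom(T,\HH^1Q)$.
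\end{proof}

\subsection{Symbols}

Let $M$ be a finite group scheme killed by $p^n$ over a finite separable extension $L$ of $K$. By the Cartier pairing, a flat cohomology class $y\in\HH^1(L,M^D)$ defines a morphism $\underline M\to\Z/p^n(1)[1]$. For $u\in(R_L^\times)^r$, cup product with $\{u_1,\dots,u_r\}$ gives the \emph{symbol}
\[
\{y,u\}\in\HH^{r+1}(L,M^D(r)).
\]
It is functorial in $M$ and independent of $n$. If $M$ is the kernel of an isogeny $B_L\to\tilde B_L$ and $b'\in B'_L(L)$, we write $\{b',u\}$ for $\{\delta b',u\}$.

In this subsection we assume that $f$ is the Weil restriction of such an isogeny. The case $L=K$ is allowed. Corestriction identifies $\HH^{r+1}(L,M^D(r))$ with $\bH(k)$. Let $B'$ be the N\'eron model of $B'_L$, and put
\begin{align*}
\Lambda'(S)&=\ker\bigl(B'(h(S)\otimes_RR_L)\to B'(S\otimes_kl)\bigr),\\
\bU(S)&=\bigl((h(S)\otimes_RR_L)^\times\bigr)^r.
\end{align*}
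The group $\Lambda'$ is strictly pro-split and contains all small congruence subgroups of $A'_K=\Res_{L/K}B'_L$. For $u\in\bU(S)$, the cup product $b'\mapsto\{b',u\}$ is a morphism $\sigma_u\colon\Lambda'\to\DD C$ over $S$, compatible with base change.

The scheme $\bU$ is the limit of a sequence of smooth $k$-varieties, and $\bU(k)$ maps onto the $k$-points of each. Choose a countable set $\Sigma\subseteq\bU(k)$ with Zariski dense image in all of them. In characteristic $p$ we also require that the forms
\[
\omega_u=\dlog u_1\wedge\dots\wedge\dlog u_r,\qquad u\in\Sigma,
\]
span $\Omega^r_L$. This is possible because $L$ has a $p$-basis consisting of units.

\begin{lemma}\label{open}
The sheaf $\bH_\Sigma=\bH/\sum_{u\in\Sigma}\sigma_u(\Lambda')$ is ind-unipotent.
\end{lemma}

\begin{proof}
A morphism from $\Lambda'$ to an ind-unipotent sheaf factors through a split quotient. So dividing an ind-unipotent sheaf by countably many such images leaves it ind-unipotent. In characteristic $0$ this finishes the proof, since $\bH$ is unipotent. In characteristic $p$ it allows us to replace $\Sigma$ by a finite subset for which the $\omega_u$ still span.

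Put $G^i=\HH^i\DD_K\underline N$. We claim that the symbol map $(A'_K)^\Sigma\to G^0$ is a surjection of sheaves over $K$. It factors through the quotient $(\HH^1\underline{N^D})^\Sigma$. Over a separable closure $F$ of $K$ it is a product over the embeddings of $L$. So it suffices to show that
\[
(\HH^1\underline{M^D})^\Sigma\longto\HH^0\DD_F\underline M
\]
is surjective for every finite $F$-group scheme $M$ of $p$-power order. As functors of $M^D$, the left side is right exact and the right side is exact in the middle. Hence we may assume that $M$ is simple. There are three cases.

For $M=\mu_p$ the target is $\sext^1(\nu_1(1),\nu_F)$, which vanishes by theorem \ref{kato}.

For $M=\alpha_p$ the target is the kernel of $C$ on $\Omega^{r+1}$, that is, $d\Omega^r$. The cup product of classes $x$ and $y$ in $\HH^1(\alpha_p)$ is the Brauer class of $\pm x\,dy$ (\cite{AM}; \cite{Mi}, III, \S6). So the map is
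\[
(y_u)\longmapsto\pm\sum dy_u\wedge\omega_u=\pm\,d\Bigl(\sum y_u\omega_u\Bigr),
\]
which is surjective.

For $M=\Z/p$ the map is $(y_u)\mapsto\sum\dlog y_u\wedge\omega_u\in\nu_1(r+1)$. It comes from a morphism of algebraic groups $(\Res_{F/F^p}\G_m)^\Sigma\to Z$ over $F^p$. To describe $Z$, write an $(r+1)$-form as $\sum_ec_ez^e\dlog z$, with a $p$-basis $z$ and $c_e\in F^p$. The equation of $Z$ is $c_0=\sum_ec_e^pz^{pe}$. Thus $Z$ is smooth and connected, and its tangent space $c_0=0$ is $d\Omega^r_F$. The differential of the morphism is the surjection of the previous case. So the morphism is smooth and surjective, hence surjective on $F^p$-points. The claim follows.

By lemma \ref{cong} (iii) there is an exact sequence
\[
0\longto\Psi^1G^{-1}\longto\bH\longto\Psi^0G^0\longto0 .
\]
By the claim and lemma \ref{cong} (ii), some congruence subgroup $\Lambda\subseteq(\Lambda')^\Sigma$ maps onto a congruence subgroup $\Lambda''$ of $G^0$, with strictly pro-split kernel $\Lambda_0$. The cokernel of $\Lambda\to\bH$ is an extension of $\Psi^0G^0/\Lambda''$ by the cokernel of $\Lambda_0\to\Psi^1G^{-1}$. Both are ind-unipotent. We conclude by the first paragraph.
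\end{proof}

The next proposition is the central step.

\begin{prop}\label{generate}
The morphism $\theta\colon\bH\to\bX$ is surjective. If $B_L$ has semistable reduction, every element of the kernel of $\bH(k)\to\bX(k)$ is a finite sum of symbols $\{b',u\}$.
\end{prop}

\begin{proof}
The cokernel of $\theta$ is also the cokernel of $\bH_\Sigma\to\bX/\sum\theta\sigma_u(\Lambda')$, so it is ind-unipotent. Embed it into some $T^\vee$. The resulting morphism $\bX\to T^\vee$ is killed by $\theta^*$, so it vanishes by lemma \ref{kummer} (iv). Hence $\theta$ is surjective.

Now let $B_L$ be semistable. Embed $\bH_\Sigma$ into some $T^\vee$, and let $\varphi\colon\bH\to T^\vee$ be the composite. It suffices to show that $\varphi$ factors through $\theta$, for then
\[
\ker\theta\subseteq\ker\varphi=\sum_{u\in\Sigma}\sigma_u(\Lambda'),
\]
and we can evaluate at $k$. By lemma \ref{kummer} (iv), we must show that the associated morphism $\psi\colon T\to\HH^1Q$ is zero.

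Let $k'$ be a geometric point and $\tau\in T(k')$. Put $L'=L\otimes_KK_{k'}$. The composite
\[
x\colon\DD C\longto\bH\xrightarrow{\ \varphi\ }T^\vee\xrightarrow{\ \tau\ }\nu[1]
\]
is, by reflexivity, an element of $\HH^1(K_{k'},N)=\HH^1(L',M)$. Its image $\alpha\in\HH^1(L',B_L)[p^n]$ is $\psi(\tau)$.

For every $S$ we have $\Hom_S(\Lambda',\nu[1])=\Lambda'^\vee(S)$. So $u\mapsto x\circ\sigma_u$ is a morphism of sheaves of sets $\bU\to\Lambda'^\vee$ over $k'$. It vanishes on $\Sigma$, by the definition of $\varphi$. It has values in a split subgroup of $\Lambda'^\vee$, and hence factors through one of the varieties in which $\Sigma$ is dense. Therefore it vanishes identically.

Let $k''\supseteq k'$ be any relatively perfect field. Evaluating at $b'\in\Lambda'(k'')$ and $u\in\bU(k'')$, we get
\[
\partial\cores(\alpha,b',u)=0 .
\]
By lemma \ref{cores}, this says that $(\alpha,b',u)=0$ for all relatively perfect extensions of the residue field of $L'$, all $u$, and all $b'$ in the kernel of reduction. By theorem \ref{detect}, applied over $L'$, only finitely many $\alpha$ have this property. Thus $\psi(T(k'))$ is finite for every geometric point $k'$.

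Finally, let $k'$ be a separable closure of the function field of $T^{\mathbb N}$. Two of the tautological points of $T(k')$ have the same image under $\psi$. Their difference lies over the generic point of $T$. By lemma \ref{ind} (ii), $\psi=0$.
\end{proof}

\subsection{Symbols and Grothendieck's Pairing}

Let $A_K$ be arbitrary and let $f$ be multiplication by $p^n$. We write $P(n)$, $C(n)$ and $\theta_n\colon\bH_n\to\bX_n$ for the objects above. Pro-split groups have no non-zero morphism to $\nu$, so $\shom(\bA,\nu)=\shom(A_k,\nu)$. Hence there is an exact sequence
\begin{equation}\label{Xn}
0\longto\shom(A_k,\nu)/p^n\xrightarrow{\ \iota\ }\bX_n\longto\sext^1(\bA,\nu)[p^n]\longto0 .
\end{equation}

Let $L/K$ be finite and separable, $a'\in A'_K(L)$ and $u\in(R_L^\times)^r$. Denote by $\{a',u\}_{L/K}\in\bH_n(k)$ the corestriction of $\{a',u\}$. Grothendieck's pairing over $L$ gives a character
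\[
\chi\colon\phi\longto\Q/\Z,\qquad x\longmapsto\langle x_L,a'\rangle .
\]
The element $\omega=N_{l/k}\{\bar u_1,\dots,\bar u_r\}$ of $K_r(k)$ gives a morphism $\Q/\Z\to\QZ\to\nu$. Let $\chi\otimes\omega\colon A_k\to\nu$ be the composite.

\begin{prop}\label{compare}
We have $\theta_n\{a',u\}_{L/K}=\pm\,\iota(\chi\otimes\omega)$.
\end{prop}

\begin{proof}
The point $a'$ is an extension of $A_L$ by $\G_m$, that is, a morphism $A_L\to\G_m[1]$. Up to sign and shift, the Weil pairing with $\delta a'$ is the derived reduction of this morphism modulo $p^n$.

Let $\mathscr G$ be the N\'eron model of $\G_m$ over $R_L$. The extension $a'$ prolongs to an extension of the N\'eron model of $A_L$ by $\mathscr G$. The induced extension of the group of components by $\Z$ defines Grothendieck's pairing with $a'$ (\cite{SGA7}, VIII, \S\S6--7, and IX, 1.2).

Take points in $h(S)\otimes R_L$ and pull back to $\bA$. By smoothness we get an extension of sheaves $\bA\to\mathbf L[1]$, where $\mathbf L(S)=\mathscr G(h(S)\otimes R_L)$. Its push-out along the valuation $v\colon\mathbf L\to\Z$ is
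\[
\bA\xrightarrow{\ \chi\ }\Q/\Z\longto\Z[1].
\]

By functoriality of the cup product, $\theta_n\{a',u\}_{L/K}$ is, up to sign, the composite
\[
\bA\otimes^{\rm L}\Z/p^n\longto\mathbf L[1]\otimes^{\rm L}\Z/p^n\longto\nu[1].
\]
The second arrow is induced by $y\mapsto\tr\cores\{y,u_1,\dots,u_r\}$. The tame symbol commutes with norms, so this map is $y\mapsto\pm v(y)\omega$ on geometric points. By lemma \ref{ind} (ii) the same holds on $\mathbf L$. Hence the composite is the reduction of $\chi\otimes\omega$ modulo $p^n$, followed by the boundary $\nu\otimes^{\rm L}\Z/p^n\to\nu[1]$. By naturality of the boundary, this is $\pm\iota(\chi\otimes\omega)$.
\end{proof}

\subsection{The Pairings of Bester, Shafarevich and Grothendieck}

Let $\mathcal N$ be a finite flat $R$-group scheme of $p$-power order, with generic fibre $N$. By Raynaud's theorem (\cite{BBM}, 3.1.1), it is the kernel of an isogeny $A\to\tilde A$ of abelian schemes. Put $P_{\mathcal N}=[\bA\to\tilde\bA]$. Comparing two embeddings with their product shows that $P_{\mathcal N}$ is well defined in the derived category.

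\begin{thm}[Bester's Pairing]\label{bester}
Symbols and cup product give an exact sequence
\[
\HH^1(R,\mathcal N^D)\otimes(R^\times)^{\otimes r}\longto\HH^{r+1}(K,N^D(r))\longto\Hom(P_{\mathcal N},\nu)\longto0 .
\]
\end{thm}

\begin{proof}
The Kummer map $A'(R)\to\HH^1(R,\mathcal N^D)$ is surjective, since $R$ is strictly henselian. By proposition \ref{generate}, it remains to show that $\theta$ kills the symbols $\{a',u\}$. They are obtained by restriction along $N\subseteq A_K[p^n]$ from the symbols of proposition \ref{compare}. Those are killed because $\phi=0$.
\end{proof}

For $r=0$, the cokernel of the first map is the local cohomology group $\HH^2_k(R,\mathcal N^D)$. The last term is then the dual of Bester's group $\mathscr F(\mathcal N)=\operatorname{coker}(\pi_1\bA\to\pi_1\tilde\bA)$.

\begin{thm}[Shafarevich's Pairing]\label{shaf}
For every abelian variety $A_K$, the sequence \eqref{main} is exact. It remains exact if the sum is replaced by the term of a single $L$ over which $A_K$ has semistable reduction.
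\end{thm}

\begin{proof}
Pass to the colimit over $n$ in \eqref{Xn}. The transition maps are multiplication by $p$ on the left and inclusion on the right. By \eqref{limit}, the groups $\Ext^i(\bA,\nu)$ are $p$-primary torsion. So $\varinjlim\bX_n(k)=\Ext^1(\bA,\nu)$, and the second map of \eqref{main} is $\varinjlim\theta_n$. It is surjective by proposition \ref{generate}, and it kills all symbols by proposition \ref{compare}. Let $Z_n$ be the kernel of $\theta_n$ on $k$-points, and put $Z(A_K)=\varinjlim Z_n$.

We show that $Z(A_K)$ is divisible. Dualise the triangle $P(n)\to P(n+1)\to P(1)$ and its analogue for $C$. By lemma \ref{kummer} (iii), we get a commutative diagram with exact rows
\[
\begin{array}{ccccccc}
\bH_1&\longto&\bH_{n+1}&\longto&\bH_n&\longto&0\\
\big\downarrow&&\big\downarrow&&\big\downarrow\\
\bX_1&\longto&\bX_{n+1}&\longto&\bX_n&\longto&0 .
\end{array}
\]
Since $\theta_1$ is surjective, so is $Z_{n+1}\to Z_n$. The composite $Z_{n+1}\to Z_n\to Z_{n+1}$ is multiplication by $p$. This proves divisibility.

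Choose $L/K$ of degree $d$ with $A_L$ semistable, and put $B_K=\Res_{L/K}A_L$. The inclusion $i\colon A_K\to B_K$ and the norm $\mathrm{Nm}\colon B_K\to A_K$ satisfy $\mathrm{Nm}\circ i=d$. The groups $\bH_n$, $\bX_n$ and $Z$ are contravariant in the abelian variety. Let $z\in Z(A_K)$. By proposition \ref{generate}, the element $\mathrm{Nm}^*z$ of $Z(B_K)$ is a sum of symbols $\{a',u\}$ with $a'\in A'_K(L)$. The map $i^*$ is corestriction. So $dz=i^*\mathrm{Nm}^*z$ is a sum of symbols $\{a',u\}_{L/K}$. Since $Z(A_K)=d\,Z(A_K)$, the theorem follows.
\end{proof}

Let $\bS_n$ be the kernel of $\bH_n\to\sext^1(\bA,\nu)$. By theorem \ref{shaf}, its geometric points are the classes that become sums of symbols with coefficients in $A'_K[p^\infty](r)$. This description involves only $A'_K$.

\begin{thm}[Grothendieck's Pairing]\label{groth}
For every abelian variety $A_K$ and every $n$, cup product induces a morphism $\gamma\colon\bS_n\to\shom(A_k,\nu)/p^n$ with the following properties.
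\begin{enumerate}
\item It is surjective, and its kernel has no non-zero morphism to a wound group.
\item For $a'\in A'_K(K)$ and $u\in(R^\times)^r$, it sends $\{a',u\}$ to Grothendieck's character $\langle-,a'\rangle$ of $\phi$, tensored with $\pm\{\bar u_1,\dots,\bar u_r\}$.
\item Suppose that $A_k^0$ is unipotent and that $p^n$ kills the $p$-primary part $A_{k,(p)}$ of $A_k$. Then $\bS_n$ has a largest wound quotient. The morphism $\gamma$ pairs it perfectly, with values in $\nu$, with the largest wound quotient of $A_{k,(p)}$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{Xn}, $\bS_n$ is the preimage under $\theta_n$ of the image of $\iota$. Put $\gamma=\iota^{-1}\theta_n$. It is surjective by proposition \ref{generate}, and (ii) is proposition \ref{compare}.

The kernel $\bZ$ of $\gamma$ is that of $\theta_n$. Consider the exact sequence
\begin{multline*}
\Hom(\bX_n,\nu)\to\Hom(\bH_n,\nu)\to\Hom(\bZ,\nu)\\
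\to\Ext^1(\bX_n,\nu)\to\Ext^1(\bH_n,\nu).
\end{multline*}
For $M=P(n)$ or $C(n)$, lemma \ref{kummer} (iii) and reflexivity give
\[
\Hom(\HH^0\DD M,\nu)=(\HH^0M)(k),\qquad \Ext^1(\HH^0\DD M,\nu)\subseteq(\HH^1M)(k).
\]
So the first arrow of the sequence is bijective and the last is injective, by lemma \ref{kummer} (ii). Hence $\Hom(\bZ,\nu)=0$.

A wound group $W$ has the form $\shom(W',\nu)$ with $W'$ wound. Since $W'(k)$ is dense, $W$ embeds into a product of copies of $\nu$. This proves (i).

In the situation of (iii), the target of $\gamma$ is $\shom(A_{k,(p)},\nu)$. By theorem \ref{kato} (iii), it is wound and dual to the largest wound quotient of $A_{k,(p)}$. By (i), it is the largest wound quotient of $\bS_n$.
\end{proof}

\begin{remark}
For $r=0$ we have $\bS_n=\bA'/p^n$, and wound groups are finite. Statements (i) and (ii) then say that Grothendieck's pairing is perfect on $p$-parts, which is Suzuki's theorem.

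For $r=1$, consider an example of the kind found in \cite{BB}. Let $L/K$ be separable of degree $p$, with residue field $k^{1/p}$. Let $A_K$ be the Weil restriction of a Tate curve over $L$ with $p$ components. Then $\phi=\Z/p$, and Grothendieck's pairing is $p$ times that of the curve, hence zero. So $\gamma$ kills all symbols defined over $K$. On the other hand, the curve is a direct factor of $A_L$, and $N_{l/k}$ is surjective. By proposition \ref{compare}, every $\chi\otimes\omega$ with $\chi\in\Hom(\phi,\Q/\Z)$ and $\omega\in k^\times$ is therefore the image of a symbol $\{a',u\}_{L/K}$.
\end{remark}

\end{document}
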